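\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{oq}{Open Question}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\newcommand{\congestSTD}{\textsc{Congest}\xspace}
\newcommand{\congest}[1]{\textsc{Congest\ensuremath{(#1)}}\xspace}
\newcommand{\local}{\textsc{Local}\xspace}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\ZL}{\mathbb{Z}_L}
\newcommand{\good}{\mathcal{E}}
\newcommand{\Ps}{\operatorname{Pr}_{\good}}

\title{Symmetry Breaking under Congestion:\\ Separating \textsc{Congest} from \textsc{Local} at Diameter Three}
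\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that limited bandwidth slows down two classical symmetry breaking problems. On $n$-node networks of diameter $3$, every problem can be solved in $3$ rounds of the \local model. On the same networks, we prove two lower bounds for randomized algorithms with $B$-bit messages:
\begin{enumerate}
\item Finding a maximal independent set (MIS) takes $\Omega\big(\log(n/B)/\log\log(n/B)\big)$ rounds.
\item Finding a maximal matching takes $\Omega\big(\sqrt{\log(n/B)}\big)$ rounds.
\end{enumerate}
To our knowledge, these are the first separations between \local and \congestSTD for either problem. For every $B\le n^{1-\varepsilon}$, the first bound is within a factor $O(\log\log n)$ of the running time of Luby's algorithm. Its dependence on $B$ is also nearly tight. Both proofs use a form of round elimination that remains valid when all nodes are given a long string of arbitrary advice about the input.
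\end{abstract}

\section{Introduction}

Suppose that $n$ people want to form a committee in which no two members know each other, while everybody else knows some member. Any two people are linked by a chain of at most three acquaintances, and once a day each person may write to each acquaintance. If letters can be arbitrarily long, three days suffice: everyone learns the whole network and applies the same rule to it. How many days are needed if a letter holds only $O(\log n)$ bits?

This is the MIS problem on networks of diameter $3$, first in the \local model and then in the \congestSTD model. The algorithms of Luby~\cite{Luby86} and of Alon, Babai and Itai~\cite{ABI86} take $O(\log n)$ rounds of \congestSTD. As far as we know, a constant number of rounds had not been ruled out. Abboud, Censor-Hillel, Khoury and Lenzen~\cite{ACKL}, who combined locality with congestion to prove lower bounds for triangle problems, named gaps of this kind as a central target for such techniques.

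\begin{oq}[{\cite[Open Question 5]{ACKL}}]\label{oq:main}
Do symmetry breaking problems such as MIS need more rounds in \congestSTD than in \local?
\end{oq}

Khoury and Schild~\cite{KS26} recently proved that MIS takes $\Omega(\log n/\log\log n)$ rounds even in \local. So in the worst case over all $n$-node graphs, the randomized complexities of MIS in the two models differ by a factor of at most $O(\log\log n)$. A larger gap can only appear on a class of networks, and the standard parameter for describing such a class is the diameter. We show that the gap is nearly as large as it can possibly be, already at diameter~$3$.

\subsection{Prior lower bound techniques and their limits}

Indistinguishability and round elimination give the known lower bounds for MIS and maximal matching~\cite{Linial92,KMW16,BBHORS21,KS25,KS26}. These bounds hold in \local, so they cannot exceed the diameter. Reductions from $2$-party communication complexity do not help either. As observed in~\cite{ACKL}, one player can solve the problem on her side of a cut and report the status of her boundary nodes, and the other player can then finish.

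A natural way to combine the two approaches is to start from a graph that is hard for \local and to add shortcuts of small total bandwidth. To keep the shortcuts from carrying a solution, one takes many independent copies of the hard instance and lets them share the same shortcuts. This construction is easy, but it undermines the assumptions of the known proofs in two ways.

First, the endpoints of the shortcuts can learn the structure common to all copies, and agree on a coloring of it. The proof therefore cannot rely on symmetry or on an unknown topology.

Second, these endpoints see all copies at once. They can send, for example, the parity of one input bit from every copy. This single bit makes distant inputs dependent, whereas round elimination needs them to be independent. We also cannot isolate one copy by fixing the others, since the same bit then reveals an input of the remaining copy.

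\subsection{Our contribution}

We overcome both difficulties and obtain the following bounds for \congest{B} on networks of diameter $3$. They hold for any constant success probability, and with shared randomness.
\begin{enumerate}
\item Maximal matching requires $\Omega(\sqrt{\log(n/B)})$ rounds (Section~\ref{sec:mm}).
\item MIS requires $\Omega(\log(n/B)/\log\log(n/B))$ rounds (Section~\ref{sec:mis}).
\end{enumerate}
For $B\le n^{1-\varepsilon}$, these equal the best known \local lower bounds on graphs of unrestricted diameter~\cite{KS25,KS26}. They answer Open Question~\ref{oq:main} positively for both problems, when complexity is measured in terms of $n$ and the diameter $D$. In particular, neither problem has a \congestSTD algorithm whose running time depends only on $D$.

Appendix~\ref{sec:upper} gives an MIS algorithm with $O(D\log\log n+\log(n/B))$ rounds. Thus, at diameter $3$, bandwidth $n^{1-o(1)}$ is necessary for $o(\log n/\log\log n)$ rounds, while bandwidth $n/\mathrm{polylog}(n)$ suffices for $O(\log\log n)$ rounds. This addresses the question in~\cite[Open Question 4]{ACKL} about the bandwidth that the fastest algorithms need.

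We do not separate the worst-case complexities over all $n$-node graphs, and we prove nothing about coloring. Both questions remain open.

The idea of the proofs is to treat all communication over the shortcuts as advice, and to let the advice grow as rounds are eliminated. Each part of the network keeps a \emph{record}, which initially consists of this advice. We measure how well its output in a typical copy can be predicted from the record and from the inputs within distance $t$. To pass from $t$ to $t-1$, we repeatedly find a copy that obstructs the step and write its relevant outputs into the records. An entropy bound shows that this cannot continue for long. At radius $0$, the records predict the outputs of many copies. However, the records are still much shorter than the number of copies, which gives a contradiction.

\subsection{Further related work}

\paragraph{The ideas we build on.}
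Our MIS instance is a variant, with sparser connections, of the one of Khoury and Schild~\cite{KS26}: cliques placed on a graph of high girth and joined by random bipartite graphs. The use of short lists of likely outputs and of entropy on trees is also theirs. Lemma~\ref{lem:share} is a conditional form of the entropy inequalities for factors of i.i.d.\ processes~\cite{BGH19}, which inspired their argument as well. For matching we follow their self-reduction~\cite{KS25}; see also~\cite{BCDO}. Removing correlations by revealing a few coordinates is known as pinning or correlation rounding~\cite{Montanari08,RT12}. Shortcuts of low capacity are standard in lower bounds for global problems~\cite{PR00,LPP06}. What is new here is the elimination of rounds in the presence of advice, for copies that can communicate with each other.

\paragraph{Other effects of bandwidth.}
Separations between \local and \congestSTD are known for triangle detection~\cite{ACKL,AS25} and for a specially designed locally checkable problem~\cite{BCMOS21}. Assadi, Kol and Zhang~\cite{AKZ22} proved $\Omega(\log\log n)$-round lower bounds for MIS and maximal matching in the shared blackboard model. In that model a node cannot send different messages to different neighbors.

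\section{Model and Definitions}\label{sec:model}

The $n$ nodes have distinct identifiers. Each node knows $n$, its own identifier and those of its neighbors. In each round of \congest{B}, a node sends at most $B$ bits to each neighbor. Local computation is free, and the nodes may share random bits. An algorithm \emph{succeeds} if its entire output is correct.

We write $\avg$ for a uniform average, and use natural logarithms for entropy $H$, mutual information $I$ and divergence $\KL$. A random variable has \emph{size} at most $w$ if it takes at most $e^w$ values. Besides the chain rule, we use three standard facts.
\begin{itemize}
\item[(F1)] If $U_1,\dots,U_\ell$ are independent given $C$, then $\sum_i I(Z;U_i\mid C)\le I(Z;U_1,\dots,U_\ell\mid C)$.
\item[(F2)] The total variation distance satisfies $\TV(P,Q)\le\sqrt{\KL(P\|Q)/2}$.
\item[(F3)] If an event has probability $0$ under $P$ and $c$ under $Q$, then $\KL(P\|Q)\ge-\ln(1-c)\ge c$.
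\end{itemize}

\paragraph{Skeletons.}
Our networks are built over the following graphs.

\begin{theorem}[{Morgenstern~\cite[Theorem 5.13]{Morgenstern94}}]\label{thm:ramanujan}
For every power of two $q$ and every even $d\ge2$, there is a connected $(q+1)$-regular graph with $h=q^{3d}-q^d$ vertices and girth at least $\frac23\log_q h$, in which all adjacency eigenvalues other than $q+1$ have absolute value at most $2\sqrt q$.
\end{theorem}

Given $q$ and $R\ge1$, the \emph{skeleton} $\Gamma=(V,E)$ is this graph for $d=2R+2$. It has degree $k=q+1$, girth at least $2R+3$, and $k<h\le q^{6R+6}$ vertices, which we call \emph{sites}. By the eigenvalue bound, every $\alpha:V\to\mathbb{R}$ satisfies
\begin{equation}\label{eq:mixing}
\avg_{uv\in E}\alpha_u\alpha_v\ \ge\ \Big(\avg_v\alpha_v\Big)^2-\frac{2}{\sqrt k}\avg_v\alpha_v^2 .
\end{equation}

\paragraph{Views.}
Each skeleton edge carries a random \emph{input} with finitely many values, independently of the other edges. The view $F_t(v)$ of a site $v$ consists of the inputs of all edges that have an endpoint at distance less than $t$ from $v$. In particular, $F_0(v)$ is empty. The view $S_t(e)$ of an edge $e=uv$ consists of $F_t(u)$, $F_t(v)$ and the input of $e$. By the girth bound, these views are arranged as in a tree.

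\begin{observation}\label{ob:views}
Let $1\le t\le R$.
\begin{enumerate}
\item[(a)] For $e=uv$, the views $F_t(u)$ and $F_t(v)$ both contain $S_{t-1}(e)$, are independent given $S_{t-1}(e)$, and together form $S_t(e)$.
\item[(b)] For a site $v$, the $k$ views $S_{t-1}(e)$ with $e\ni v$ all contain $F_{t-1}(v)$, are independent given $F_{t-1}(v)$, and together form $F_t(v)$.
\end{enumerate}
\end{observation}

\begin{definition}[\textbf{Hub network}]
A hub network over $\Gamma$ has a set of nodes at each site $v$. One of them, the \emph{hub} of $v$, is adjacent to all other nodes at $v$. The hubs are pairwise adjacent. Every remaining edge joins nodes at the same site or at adjacent sites.
\end{definition}

A hub network has diameter at most $3$. In our constructions, the nodes and their identifiers are fixed, and only edges between non-hub nodes depend on the inputs. To reach exactly $n$ nodes, we attach leaves to one hub.

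Consider a $T$-round algorithm that succeeds with probability at least $\sigma$ on every such network. By averaging, we can fix its random bits so that the event $\good$ of success has probability at least $\sigma$ over the inputs. Let the \emph{advice} $\Pi$ consist of all messages sent between hubs, together with the indicator of $\good$.

\begin{observation}\label{ob:local}
The size of $\Pi$ is at most $(B+1)h^2T+1$. If, for every $v$, the edges incident to the nodes at $v$ are determined by $F_a(v)$, then the outputs of the nodes at $v$ are determined by $\Pi$ and $F_{T+a}(v)$.
\end{observation}

\begin{proof}
There are at most $2^{B+1}$ possibilities for each message, including silence. By induction on $i$, the states at $v$ after $i$ rounds are determined by $\Pi$ and $F_{i+a}(v)$. Indeed, every message that arrives at $v$ is part of $\Pi$, or is sent from $v$ or from an adjacent site.
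\end{proof}

\section{A Round Lower Bound for Maximal Matching}\label{sec:mm}

We begin with matching, where the way we handle the advice is easiest to see.

\begin{theorem}\label{thm:mm}
For every $\sigma\in(0,1]$ there is $c>0$ such that the following holds whenever $n/B\ge1/c$. Any \congest{B} algorithm that finds a maximal matching with probability at least $\sigma$ on every $n$-node network of diameter at most $3$ takes at least $c\sqrt{\log(n/B)}$ rounds.
\end{theorem}

The hard network contains $M$ random subgraphs of the skeleton. Besides the hubs and leaves, it has a node $(v,j)$ at site $v$ for every $j\in[M]$. The input of $e=uv$ consists of $M$ independent fair bits, and the $j$-th bit decides whether $(u,j)$ and $(v,j)$ are adjacent. We call this pair \emph{copy $j$ of $e$}. Let $\mu_e^j$ indicate that it belongs to the output matching. We write $\Ps[\,\cdot\,]=\Pr[\good\cap\,\cdot\,]$.

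\begin{definition}[\textbf{Guess}]
A guess of radius $t$ and size $w$ assigns to each site $v$ a \emph{record} $W_v$ and edges $g_v^1,\dots,g_v^M$ incident to $v$. The record is an arbitrary function of all inputs, has size at most $w$, and determines whether $\good$ holds. The edges are functions of $F_t(v)$ and $W_v$. The \emph{error} of the guess is $\avg_{v,j}\Ps[\mu^j_{g_v^j}=0]$.
\end{definition}

Conditioning on a record destroys the independence in Observation~\ref{ob:views}. The next lemma restores it for each individual copy, at the price of a longer record.

\begin{lemma}[\textbf{Pinning}]\label{lem:pin}
Let $U_1,\dots,U_\ell$ be independent given $C$, and let $W$ have size at most $w$. For $i\in[\ell]$ and $j\in[M]$, let $\beta_i^j$ be a bit determined by $(C,U_i,W)$. For every $\gamma>0$ there is a variable $W'$ that determines $W$, has size at most $w+\ell w/\gamma$, and satisfies the following for every $j$. If $P^j$ is the law of $\beta^j=(\beta_1^j,\dots,\beta_\ell^j)$ given $(C,W')$, and $Q^j$ is the product of its marginals, then $\E\,\TV(P^j,Q^j)\le\sqrt\gamma$.
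\end{lemma}

\begin{proof}
For a tuple $Y=(Y_1,\dots,Y_\ell)$, let $\TC(Y\mid Z)=\sum_iH(Y_i\mid Z)-H(Y\mid Z)$. This is the expected divergence of the conditional law of $Y$ from the product of its marginals. Start with $W^0=W$. As long as some index $j_r$ has $\TC(\beta^{j_r}\mid C,W^{r-1})>\gamma$, set $W^r=(W^{r-1},\beta^{j_r})$.

After $m$ steps, let $Y_i=(\beta_i^{j_1},\dots,\beta_i^{j_m})$ and $U=(U_1,\dots,U_\ell)$. Then
\[
m\gamma\le\sum_{r=1}^m\TC(\beta^{j_r}\mid C,W^{r-1})\le\TC(Y\mid C,W)\le\TC(U\mid C,W)\le\TC(U\mid C)+H(W)\le w.
\]
The second inequality uses the chain rule and the fact that conditioning reduces entropy. The third is data processing, since $Y_i$ is a function of $U_i$ given $(C,W)$. So the process stops after at most $w/\gamma$ steps. Let $W'$ be its last variable, and apply (F2) and Jensen's inequality.
\end{proof}

\begin{lemma}[\textbf{Eliminating a round}]\label{lem:mmstep}
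Let $k\ge12$ and $1\le t\le R$. If there is a guess of radius $t$, size $w$ and error $\varepsilon$, then there is a guess of radius $t-1$, size $k^{11}w$ and error at most $44\varepsilon+10/k$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:pin} twice, with $\gamma=k^{-4}$. All records below determine whether $\good$ holds, so we may restrict inequalities between conditional probabilities to $\good$. Let $\beta_{v,e}^j$ indicate that $g_v^j=e$. Put $\varepsilon_v^j=\Ps[\mu^j_{g_v^j}=0]$ and $\eta_{v,e}^j=\Ps[\beta_{v,e}^j\ne\mu_e^j]$. On $\good$, a wrong guess causes at most two disagreements at $v$, and a right guess causes none. Hence $\sum_{e\ni v}\eta_{v,e}^j\le2\varepsilon_v^j$.

\emph{From sites to edges.} For $e=uv$, apply the lemma with $C=S_{t-1}(e)$, the views $F_t(u)$ and $F_t(v)$, the variable $(W_u,W_v)$, and the bits $\beta_{u,e}^j,\beta_{v,e}^j$. This gives a variable $W_e$ of size at most $6k^4w$. Let $D_e^j$ be a most likely value of $\beta_{u,e}^j$ given $(S_{t-1}(e),W_e)$. Two independent bits with means $x$ and $y$ differ with probability at least $\min\{x,1-x\}$. Therefore
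\[
\Ps[D_e^j\ne\beta_{u,e}^j]\le\Ps[\beta_{u,e}^j\ne\beta_{v,e}^j]+k^{-2},
\qquad\text{so}\qquad
\Ps[D_e^j\ne\mu_e^j]\le2(\eta_{u,e}^j+\eta_{v,e}^j)+k^{-2}.
\]
Setting $\zeta_v^j=\sum_{e\ni v}\Ps[D_e^j\ne\mu_e^j]$, we obtain $\avg_{v,j}\zeta_v^j\le8\varepsilon+1/k$.

\emph{From edges to sites.} For a site $v$, apply the lemma with $C=F_{t-1}(v)$, the $k$ views $S_{t-1}(e)$ for $e\ni v$, the variable $(W_e)_{e\ni v}$, and the bits $D_e^j$. This gives a record $W'_v$ of size at most $6k^5w(1+k^5)\le k^{11}w$. The vector $D^j=(D_e^j)_{e\ni v}$ satisfies
\[
\Ps[D^j\text{ is not a unit vector}]\le\varepsilon_v^j+\zeta_v^j .
\]

We claim that if a product law $Q$ on $\{0,1\}^k$ gives mass $\theta$ to non-unit vectors, then some unit vector has mass at least $1-4\theta$. Draw two independent samples, and form a third by taking each coordinate from one of them at random. The third sample also has law $Q$. If the first two are distinct unit vectors, then the third is a non-unit vector with probability $1/2$. So the first two are distinct unit vectors with probability at most $2\theta$, and they are the same unit vector with probability at least $1-4\theta$. The claim follows.

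Let the new guess for $(v,j)$ be the edge whose unit vector is most likely under $Q^j$. This is a function of $F_{t-1}(v)$ and $W'_v$. Passing from $P^j$ to $Q^j$ and back, the $\Ps$-probability that $D^j$ differs from this unit vector is at most $4(\varepsilon_v^j+\zeta_v^j+k^{-2})+k^{-2}$. So the new guess is wrong with $\Ps$-probability at most $4\varepsilon_v^j+5\zeta_v^j+5k^{-2}$. The average of this quantity is at most $44\varepsilon+10/k$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:mm}}
Let $q$ be the largest power of two for which $k=q+1$ satisfies $7\ln^2k\le\ln(n/B)$. We may assume that $k$ is large in terms of $\sigma$. Put $R=\lfloor(\ln k)/10\rfloor$ and $M=\lceil Be^{5\ln^2k}\rceil$. Then $h\le e^{\ln^2k}$ and $h(M+1)\le n$. Suppose that the algorithm takes $T\le R-1$ rounds. By Observation~\ref{ob:local} with $a=1$, the advice has size at most $K=Be^{3\ln^2k}$, and the outputs at $v$ are determined by $\Pi$ and $F_R(v)$.

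By~\eqref{eq:mixing}, every set of at least $4h/\sqrt k$ sites spans at least $4h$ skeleton edges. By a union bound, a given copy has an independent set of this size with probability at most $2^h2^{-4h}$. On $\good$, the unmatched nodes of each copy are independent, and at most $h$ nodes in total are matched to hubs. Take $W_v=\Pi$, and let $g_v^j$ be the skeleton edge along which $(v,j)$ is matched, or an arbitrary edge if there is none. This is a guess of radius $R$ and size $K$, with error at most
\[
4/\sqrt k+2^{-3h}+1/M\le5/\sqrt k .
\]
Applying Lemma~\ref{lem:mmstep} $R$ times gives a guess of radius $0$, size $Kk^{11R}\le M/16$, and error at most $44^R\cdot6/\sqrt k\le6k^{-0.1}$.

At radius $0$, each value of $W_v$ fixes all $M$ guesses of $v$. For fixed guesses, more than $3M/4$ of the guessed edges are present in their copies with probability at most $e^{-M/8}$, by Hoeffding's inequality. A union bound over the values of $W_v$ shows that the error is at least $(\sigma-e^{-M/16})/4\ge\sigma/5$. This is a contradiction for large $k$. Hence $T\ge R=\Omega(\sqrt{\log(n/B)})$.
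\end{proofof}

\section{A Round Lower Bound for Maximal Independent Set}\label{sec:mis}

This section proves our main result.

\begin{theorem}\label{thm:mis}
For every $\sigma\in(0,1]$ there is $c>0$ such that the following holds whenever $n/B\ge1/c$. Any \congest{B} algorithm that finds an MIS with probability at least $\sigma$ on every $n$-node network of diameter at most $3$ takes at least
\[
c\cdot\frac{\log(n/B)}{\log\log(n/B)}
\]
rounds.
\end{theorem}

In Section~\ref{sec:mm}, the error grew by a constant factor per round. Here we can afford only a small additive loss, so we replace single guesses by short lists and count entropy more carefully. Section~\ref{sec:network} describes the network. Section~\ref{sec:share} bounds the information that adjacent sites can share. Section~\ref{sec:records} uses this bound to eliminate rounds.

Let $b$ be the largest power of two with $8b\le\ln(n/B)$. Throughout, we assume that $b$ is large in terms of $\sigma$. We set
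\begin{gather*}
q=b^5,\qquad k=q+1,\qquad p=\frac bk,\qquad L=\lceil e^{2b}\rceil,\qquad s=b^8,\\
\delta=\frac{100\ln b}{b},\qquad R=\Big\lfloor\frac{\sigma}{4\delta}\Big\rfloor,\qquad K=Be^{3b},\qquad M=\lceil Be^{4b}\rceil .
\end{gather*}
Then $\ln(L+1)\le3b$, $b^{8R}\le e^{b/50}$, $h\le b^{30R+30}\le e^b$ and $h(ML+1)\le n$. We assume, for a contradiction, that the algorithm takes $T\le R-2$ rounds.

\subsection{The hard networks}\label{sec:network}

The input of a skeleton edge $uv$ contains $M$ independent random matrices $A_{uv}^j\in\{0,1\}^{\ZL\times\ZL}$. Their entries are independent and equal $1$ with probability $p$. We write $A_{vu}^j$ for the transpose. Each site $v$ also has independent uniform \emph{shifts} $\phi_v^1,\dots,\phi_v^M\in\ZL$, which we include in the input of one fixed edge incident to $v$.

Besides the hubs and leaves, the network has a clique $C_v^j=\{(v,j,x):x\in\ZL\}$ at site $v$ for every $j\in[M]$. The \emph{label} of $(v,j,x)$ is $x+\phi_v^j$. For $uv\in E$, a node of $C_u^j$ with label $x$ is adjacent to a node of $C_v^j$ with label $y$ exactly when $A_{uv}^j(x,y)=1$. Identifiers depend only on the triples. Shifting a random matrix does not change its law, so the network is independent of the shifts.

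Call a matrix \emph{dense} if each of its $b^6\times b^6$ submatrices has at least a $p/2$ fraction of ones. Call $C_v^j$ \emph{blockable} if one can choose at most one node from each adjacent clique $C_u^j$ so that the chosen nodes dominate $C_v^j$. For $f:\ZL\to\mathbb{R}_{\ge0}$, write $|f|=\sum_xf(x)$.

\begin{lemma}\label{lem:matrices}
\begin{enumerate}
\item[(a)] A given clique is blockable with probability at most $1/b$.
\item[(b)] A given matrix is not dense with probability at most $L^{-2}$.
\item[(c)] If $A$ is dense and $f,g:\ZL\to[0,1/s]$ satisfy $|f|,|g|\le1$, then
\[
\sum_{x,y}A(x,y)f(x)g(y)\ge\frac p2\big(|f||g|-b^{-2}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are at most $(L+1)^k$ choices. For each, the $L$ nodes of the clique are undominated independently, each with probability at least $(1-p)^k\ge e^{-3b/2}$. So the probability is at most $\exp(3bk-e^{b/2})\le1/b$.

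(b) Let $r=b^6$. By the Chernoff bound and a union bound, the probability is at most $L^{2r}e^{-pr^2/8}$. Since $pr/8\ge b^2/16\ge4\ln L$, this is at most $L^{-2}$.

(c) The claim is trivial unless $|f|,|g|\ge b^{-2}$. In that case, $f/|f|$ and $g/|g|$ are distributions whose probabilities are at most $b^{-6}$. Each is therefore a convex combination of uniform distributions on sets of size $b^6$, and the claim follows from density.
\end{proof}

Fix the random bits of the algorithm as in Section~\ref{sec:model}. Let $\tilde X_v^j$ be the label of the node $(v,j,x)$ with the smallest $x$ that the algorithm selects, or the label of $(v,j,0)$ if it selects none. Let $X_v^j=\tilde X_v^j$ if $\good$ holds, some node of $C_v^j$ is selected, and all $k$ matrices $A_{uv}^j$ at $v$ are dense. Otherwise, let $X_v^j=\bot$.

\begin{observation}\label{ob:X}
\begin{enumerate}
\item[(a)] The advice has size at most $K$, and $X_v^j$ is a function of $\Pi$ and $F_R(v)$.
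\item[(b)] If $uv\in E$ and $X_u^j,X_v^j\ne\bot$, then $A_{uv}^j(X_u^j,X_v^j)=0$.
\item[(c)] For each $v$, the labels $\tilde X_v^1,\dots,\tilde X_v^M$ are independent and uniform in $\ZL$.
\item[(d)] $\avg_{v,j}\Pr[X_v^j\ne\bot]\ge\sigma-3/b$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) follows from Observation~\ref{ob:local} with $a=2$. Part (b) holds because the output is an independent set on $\good$. For (c), note that $\tilde X_v^j-\phi_v^j$ is a function of the network, which is independent of the shifts. For (d), an MIS contains at most one hub, and it meets every clique that is not blockable and whose hub is not selected. By Lemma~\ref{lem:matrices}, the average is at least $\sigma-1/h-1/b-kL^{-2}\ge\sigma-3/b$.
\end{proof}

\subsection{Adjacent sites share little information}\label{sec:share}

The next lemma says that, on average, a site shares with a neighbor only an $O(1/k)$ fraction of its remaining uncertainty. It needs no symmetry, and the advice contributes only an additive term.

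\begin{lemma}\label{lem:share}
Let $(Z_v)_{v\in V}$ be functions of the inputs with $H(Z_v\mid F_R(v))\le K$ for all $v$, and let $1\le t\le R$. Then
\begin{align}
\sum_{e\ni v}I\big(Z_v;S_{t-1}(e)\mid F_{t-1}(v)\big)&\le H(Z_v\mid F_{t-1}(v))-H(Z_v\mid F_t(v))\quad\text{for every }v,\label{eq:branch}\\
\avg_{e=uv}I\big(Z_u;Z_v\mid S_{t-1}(e)\big)&\le\frac2k\avg_vH(Z_v\mid F_t(v))+2K.\label{eq:share}
\end{align}
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:branch} is (F1) applied to Observation~\ref{ob:views}(b). For $e=uv$ and $r\le R$, define
\[
\Psi_r(e)=H(Z_u\mid F_r(u))+H(Z_v\mid F_r(v))-H(Z_u,Z_v\mid S_r(e)).
\]
Let $r\ge1$ and $S=S_{r-1}(e)$. Expanding the entropies gives
\[
I(Z_u;Z_v\mid S)=\Psi_r(e)+I(Z_u;F_r(u)\mid S)+I(Z_v;F_r(v)\mid S)-I(Z_u,Z_v;S_r(e)\mid S).
\]
By (F1) and Observation~\ref{ob:views}(a), the subtracted term is at least the sum of the two terms before it. Hence
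\begin{equation}\label{eq:psi}
I(Z_u;Z_v\mid S_{r-1}(e))\le\Psi_r(e).
\end{equation}
Since $S$ contains $F_{r-1}(u)$ and $F_{r-1}(v)$, we also have
\[
\Psi_{r-1}(e)=I(Z_u;Z_v\mid S)+I(Z_u;S\mid F_{r-1}(u))+I(Z_v;S\mid F_{r-1}(v)).
\]
Summing over the edges, and using \eqref{eq:psi} and~\eqref{eq:branch}, we get
\[
\sum_e\Psi_{r-1}(e)\le\sum_e\Psi_r(e)+\sum_v\big[H(Z_v\mid F_{r-1}(v))-H(Z_v\mid F_r(v))\big].
\]
These inequalities telescope over $r=t+1,\dots,R$. Since $\Psi_R(e)\le2K$, we obtain
\[
\sum_e\Psi_t(e)\le2K|E|+\sum_vH(Z_v\mid F_t(v)).
\]
Now apply \eqref{eq:psi} with $r=t$, and divide by $|E|=hk/2$.
\end{proof}

\subsection{Records and lists}\label{sec:records}

\begin{definition}[\textbf{Local record}]
A local record of size $w$ is a family $W=(W_v)_{v\in V}$ in which $W_v$ is a function of $\Pi$ and $F_R(v)$, and has size at most $w$. For $0\le t\le R$, its \emph{lists} and its \emph{predictability} at radius $t$ are
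\begin{align*}
\Lambda_t(v,j;W)&=\big\{x\in\ZL:\ \Pr[X_v^j=x\mid F_t(v),W_v]\ge1/s\big\},\\
\pi_t(W)&=\avg_{v,j}\Pr\big[X_v^j\in\Lambda_t(v,j;W)\big].
\end{align*}
\end{definition}

A list has at most $s$ elements and is determined by $F_t(v)$ and $W_v$. We first show that a short record predicts almost nothing at radius $0$.

\begin{lemma}\label{lem:zero}
Every local record $W$ of size $w$ has $\pi_0(W)\le w/M+2s/L$.
\end{lemma}

\begin{proof}
Fix $v$. Each value $z$ of $W_v$ specifies $M$ lists. Let $N_z$ be the number of indices $j$ for which $\tilde X_v^j$ lies in the $j$-th of these lists. By Observation~\ref{ob:X}(c),
\[
\E e^{N_z}\le\big(1+(e-1)s/L\big)^M\le e^{2sM/L}.
\]
Hence $\E N_{W_v}\le\ln\sum_z\E e^{N_z}\le w+2sM/L$. Finally, if $X_v^j$ lies in a list, then it equals $\tilde X_v^j$.
\end{proof}

The main step trades one round for a longer record.

\begin{lemma}[\textbf{Eliminating a round}]\label{lem:step}
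Let $1\le t\le R$, and let $W$ be a local record of size $w\ge K$. Then there is a local record $W'$ of size $b^8w$ with $\pi_{t-1}(W')\ge\pi_t(W)-\delta$.
\end{lemma}

\begin{proof}
Suppose that there is none. We collect many labels that are predictable at radius $t$ but not at radius $t-1$. The first property implies that adjacent sites share little information about these labels. The second implies that they must share much information in order to avoid conflicts.

\emph{Collecting the labels.}
Let $m=\lceil b^6w\rceil$. Starting from $W^0=W$, we define local records $W^1,\dots,W^m$ by appending one element of $\ZL\cup\{\bot\}$ at a time. All of them have size at most $w+3bm\le b^8w$. Given $W^{i-1}$, call $(v,j)$ \emph{fresh} if
\[
X_v^j\in\Lambda_t(v,j;W)\setminus\Lambda_{t-1}(v,j;W^{i-1}).
\]
The average probability of being fresh is at least $\pi_t(W)-\pi_{t-1}(W^{i-1})>\delta$. So we can fix an index $j_i$ with
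\[
\delta_i:=\avg_v\Pr[(v,j_i)\text{ is fresh}]>\delta .
\]
Let $Y_v^i=X_v^{j_i}$ if $(v,j_i)$ is fresh, and $Y_v^i=\bot$ otherwise. Set $W_v^i=(W_v^{i-1},Y_v^i)$, which is again a function of $\Pi$ and $F_R(v)$.

Put $Z_v=W_v^m$. Then $H(Z_v\mid F_R(v))\le H(\Pi)\le K$, so Lemma~\ref{lem:share} applies. We bound the quantity
\[
J=\avg_{e=uv}I\big(Z_u;Z_v\mid S_{t-1}(e)\big)
\]
from both sides.

\emph{The upper bound.}
Let $\theta=\Pr[Y_v^i\ne\bot]$. Given $F_t(v)$ and $W_v$, the variable $Y_v^i$ is either $\bot$ or one of at most $s$ known labels. Its conditional entropy is therefore at most $\theta\ln(e/\theta)+\theta\ln s$. By concavity, the average of this bound over $v$ is at most $\delta_i\ln(es/\delta_i)\le10\,\delta_i\ln b$. Thus
\[
\avg_vH(Z_v\mid F_t(v))\le w+10\ln b\sum_i\delta_i ,
\]
and \eqref{eq:share} gives
\begin{equation}\label{eq:upper}
kJ\le2w+2kK+20\ln b\sum_i\delta_i .
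\end{equation}

\emph{The lower bound.}
For $e\ni v$, let $a_{v,e}^i$ be the conditional law of $Y_v^i$ given $(S_{t-1}(e),W_v^{i-1})$. Let $\bar a_v^i$ be its conditional law given $(F_{t-1}(v),W_v^{i-1})$. For $e=uv$, let $P_e^i$ be the conditional law of $(Y_u^i,Y_v^i)$ given $(S_{t-1}(e),W_u^{i-1},W_v^{i-1})$. The chain rule gives
\[
I(Z_u;Z_v\mid S_{t-1}(e))=I(W_u;W_v\mid S_{t-1}(e))+\sum_i\E\,\KL\big(P_e^i\,\big\|\,a_{u,e}^i\otimes a_{v,e}^i\big).
\]
The matrix $A=A_{uv}^{j_i}$ is part of $S_{t-1}(e)$. By Observation~\ref{ob:X}(b), $P_e^i$ gives no mass to pairs with $A(x,y)=1$. So (F3) yields
\begin{equation}\label{eq:conflict}
I(Z_u;Z_v\mid S_{t-1}(e))\ge\sum_i\E\,c_e^i,\qquad\text{where}\quad c_e^i=\sum_{x,y\in\ZL}A(x,y)\,a_{u,e}^i(x)\,a_{v,e}^i(y).
\end{equation}

We have $\bar a_v^i(x)\le1/s$ for every $x\in\ZL$. Indeed, $\bar a_v^i(x)=0$ if $x\in\Lambda_{t-1}(v,j_i;W^{i-1})$. Otherwise, $\bar a_v^i(x)\le\Pr[X_v^{j_i}=x\mid F_{t-1}(v),W_v^{i-1}]<1/s$. Define
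\[
\alpha_v^i=\bar a_v^i(\ZL),\qquad\tau_{v,e}^i=\TV(a_{v,e}^i,\bar a_v^i),\qquad f_{v,e}^i(x)=\min\{a_{v,e}^i(x),\bar a_v^i(x)\}\quad(x\in\ZL).
\]
Then $f_{v,e}^i\le1/s$ and $\alpha_v^i-\tau_{v,e}^i\le|f_{v,e}^i|\le\alpha_v^i\le1$. Consequently,
\begin{equation}\label{eq:pointwise}
c_e^i\ge\frac p2\big(|f_{u,e}^i||f_{v,e}^i|-b^{-2}\big)\ge\frac p2\big(\alpha_u^i\alpha_v^i-\tau_{u,e}^i-\tau_{v,e}^i-b^{-2}\big).
\end{equation}
If $A$ is dense, the first inequality follows from Lemma~\ref{lem:matrices}(c). If $A$ is not dense, then $Y_u^i=\bot$ with certainty given $S_{t-1}(e)$. In that case $f_{u,e}^i=0$, and the inequality is trivial.

It remains to average~\eqref{eq:pointwise}. For every site $v$, the chain rule and~\eqref{eq:branch} give
\[
\sum_{e\ni v}\sum_i\E\,\KL(a_{v,e}^i\|\bar a_v^i)\le\sum_{e\ni v}I\big(Z_v;S_{t-1}(e)\mid F_{t-1}(v)\big)\le H(Z_v)\le w+3bm\le4bm .
\]
By (F2) and Jensen's inequality, the average of $\E\,\tau_{v,e}^i$ over $e\ni v$ and $i$ is at most $\sqrt{2b/k}\le\sqrt2\,b^{-2}$. Next, $\alpha_v^i$ does not depend on $e$, and $\E\avg_v\alpha_v^i=\delta_i$. Applying \eqref{eq:mixing} to every outcome, and then Jensen's inequality, gives
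\[
\E\avg_{uv\in E}\alpha_u^i\alpha_v^i\ge\delta_i^2-2/\sqrt k\ge\delta_i^2-b^{-2}.
\]
Combining these estimates with \eqref{eq:conflict} and~\eqref{eq:pointwise}, and using $kp=b$ and $\delta_i>\delta$, we get
\begin{equation}\label{eq:lower}
kJ\ge\frac b2\sum_i\big(\delta_i^2-5b^{-2}\big)\ge\frac{b\delta}{4}\sum_i\delta_i=25\ln b\sum_i\delta_i .
\end{equation}

\emph{The contradiction.}
By \eqref{eq:upper}, \eqref{eq:lower} and $K\le w$, we have
\[
5\ln b\sum_i\delta_i\le2(k+1)w\le4b^5w .
\]
However, $\sum_i\delta_i\ge m\delta\ge100\,b^5w\ln b$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:mis}}
Start with the local record $W_v=\Pi$, of size $K$. By Observation~\ref{ob:X}(a), every $X_v^j\ne\bot$ lies in its list at radius $R$. So Observation~\ref{ob:X}(d) gives $\pi_R(W)\ge\sigma-3/b$. Applying Lemma~\ref{lem:step} $R$ times yields a local record $W'$ of size $Kb^{8R}\le M/b$ with
\[
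\pi_0(W')\ge\sigma-3/b-R\delta\ge3\sigma/4-3/b .
\]
On the other hand, Lemma~\ref{lem:zero} gives $\pi_0(W')\le1/b+2s/L\le2/b$. This is a contradiction for large $b$. Hence $T\ge R-1=\Omega(b/\log b)$, and $b=\Theta(\log(n/B))$.
\end{proofof}

\section{Discussion and Open Questions}

Both proofs restrict the bandwidth only on the edges between hubs, and use nothing about $\Pi$ except its size. So the bounds also hold if all other edges have unlimited bandwidth, and if all nodes are given $B$ bits of arbitrary advice about the network. If we delete the hubs and take $B=1$, the same arguments give short proofs of the \local bounds of~\cite{KS25,KS26}, for algorithms that know the skeleton in advance.

Our separations use the small diameter to make \local fast. On general graphs, a separation for MIS would require an $o(\log n)$-round \local algorithm.

\begin{oq}
Are the worst-case complexities of MIS or maximal matching, over all $n$-node graphs, different in \local and \congestSTD?
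\end{oq}

Our networks need diameter $3$, because the bottleneck lies between two hubs.

\begin{oq}
What is the \congestSTD complexity of MIS on networks of diameter $2$?
\end{oq}

Finally, the hubs raise the maximum degree $\Delta$ so much that $(\Delta+1)$-coloring gets a very large palette. A different construction seems necessary for that problem.

\begin{oq}
Is there a class of networks on which $(\Delta+1)$-coloring is asymptotically slower in \congestSTD than in \local?
\end{oq}

\appendix

\section{MIS with Large Messages}\label{sec:upper}

For comparison, we show that the dependence on $B$ in Theorem~\ref{thm:mis} is nearly tight. The method is the sparsification of greedy MIS used in~\cite{GGKMR18,Konrad18}.

\begin{theorem}
For $\log n\le B\le n$, an MIS of a network of diameter $D$ can be found in \congest{B} in $O(D\log\log n+\log(n/B))$ expected rounds.
\end{theorem}

\begin{proof}
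Elect a leader and build a BFS tree in $O(D)$ rounds. Let $\beta=\lfloor B/\log n\rfloor$ and $\kappa=n/\beta$. By pipelining, the leader can collect any $\ell$ edges, and announce the lexicographically first MIS of the graph they form, in $O(D+\ell/\beta)$ rounds.

Suppose that the undecided nodes induce a graph of maximum degree at most $\Delta$, where initially $\Delta=n$. In one phase, sample each undecided node with probability $\rho=(\kappa\Delta)^{-1/2}$. Add the lexicographically first MIS of the sample to the output, and remove its nodes and their neighbors. The sample induces at most $\rho^2n\Delta=\beta$ edges in expectation, and its isolated nodes join without help from the leader. So the phase takes $O(D)$ expected rounds.

To analyze the phase, process the nodes in order of identifiers, and reveal the coin of a node only if it is not yet dominated. If a node survives with at least $d$ surviving neighbors, then the first $d$ coins revealed in its neighborhood all failed. This has probability at most $e^{-\rho d}$. So, except with probability $n^{-4}$, the new maximum degree is at most $5\ln n\cdot\sqrt{\kappa\Delta}$. Each phase therefore replaces the ratio $\Delta/(25\kappa\ln^2n)$ by its square root. After $O(\log\log n)$ phases, $\Delta\le50\kappa\ln^2n$.

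Now run Luby's algorithm, which reduces the expected number of edges by a constant factor in each iteration~\cite{Luby86}. After $O(\log(n\Delta/\beta))=O(\log(n/B)+\log\log n)$ iterations, at most $\beta$ edges remain in expectation. The leader collects them and completes the MIS. If a degree bound fails, the output is still correct, and this event adds only $o(1)$ to the expected running time.
\end{proof}

\end{document}
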